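\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{\it Remark}[section]
\numberwithin{equation}{section}

\renewcommand{\div}{\mathop{\mathrm{div}}}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\renewcommand{\Im}{\mathop{\mathrm{Im}}}
\newcommand{\dist}{\mathop{\mathrm{dist}}}
\newcommand{\vphi}{\varphi}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Global trajectories in a channel with no-slip walls]
{On the density of global trajectories for the 2D Navier--Stokes
equations in a channel with no-slip walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

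\begin{quote}{\normalfont\fontsize{8}{10}\selectfont
{\bfseries Abstract.} We prove the Bardos--Tartar conjecture for the 2D
Navier--Stokes equations in a periodic channel with no-slip walls, either
unforced or driven by a shear force such as a constant pressure gradient:
the values of the solutions that exist for all negative times are dense in
the phase space. The conjecture was previously known for periodic boundary
conditions. The proof is based on a Carleman estimate and a
viscosity-independent maximum principle.
\medskip

\textbf{Key words:} Navier--Stokes equations, Bardos--Tartar conjecture,
no-slip boundary condition, analytic continuation, Kolmogorov flow.
\medskip

\textbf{AMS subject classification:} 35Q30, 76D05, 76E05, 93B05.
\par}
\end{quote}

\section{Introduction}\label{S:Intro}

Bardos and Tartar \cite{BT} proved backward uniqueness for the
Navier--Stokes equations and conjectured that the solution operators
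$S(t)$, $t>0$, have dense range in the phase space $H$. The linear Stokes
system has this property. The viscous Burgers equation does not, in view of
Oleinik's inequality $\partial_xu\le1/t$. A stronger form of the conjecture
asserts the density of the set
$$
\cG=\{u(0):\ u\text{ is a solution for all }t\in\mathbb R,\
\|u(t)\|_{L_2}\le C_ue^{C_u|t|}\},
$$
which is contained in $S(t)H$ for every $t>0$.

For the 2D space-periodic system Constantin, Foias, Kukavica and Majda
\cite{CFKM} showed that $\cG$ is dense with respect to the weaker norm of
$H^{-1}$ (see \cite{Vuk} for filtered equations and \cite{GT} for the
backward behavior of other dissipative systems). The strongest result so
far is due to Barnes, Liew and Titi \cite{BLT}, who proved that in the 2D
periodic case $\cG$ is dense in the norm of $H$.

The global trajectories in \cite{CFKM}, \cite{BLT} are those with bounded
Dirichlet quotient $\|\nabla u\|^2/\|u\|^2$ as $t\to-\infty$. Their
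construction depends on the identity
\begin{equation}\label{enstrophy}
(B(u,u),Au)=0,
\end{equation}
where $A$ is the Stokes operator and $B$ is the nonlinear term. A no-slip
wall generates vorticity and destroys (\ref{enstrophy}). As far as we know,
the conjecture has remained open for every domain with such a wall.

Here we study the system
\begin{equation}\label{NS}
\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+f(x_2)e_1,\qquad\div u=0,\\
&x\in\Omega=(\mathbb R/L\mathbb Z)\times(0,L'),\qquad u|_{\partial\Omega}=0,
\end{aligned}
\end{equation}
where $u$ and $p$ are periodic in $x_1$ and $f\in L_2(0,L')$. It includes
the unforced flow and, for constant $f$, the pressure-driven channel flow.
As usual \cite{T}, $H$ and $V$ are the closures in $L_2$ and $H^1$ of the
set $\mathcal V$ of smooth solenoidal fields vanishing near the walls, $P$
is the orthogonal projection onto $H$, $A=-P\Delta$, and
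$B(u,v)=P(u\cdot\nabla v)$. Our main result (Theorem~\ref{T:main}) is that
for all $\nu$, $L$, $L'$ and $f$
\begin{equation}\label{main}
\cG\text{ is dense in }H\text{ and in }V.
\end{equation}

We look for solutions close, as $t\to-\infty$, to the laminar flow
$Ne^{-N^2t}\sin(Nx_2)e_1$, where $N$ is large (and $\nu=1$, $L'=2\pi$).
This flow is unstable. A modulated unstable wave grows on it, and when both
have decayed the Reynolds stress has left a large-scale field behind. The
difficulty lies in the past. There the Reynolds number
$\rho=e^{-N^2t}$ is unbounded, the walls carry boundary layers, and the
unstable eigenvalues fill curves as $N\to\infty$, so that there is no
uniform spectral gap.

We overcome this with a Carleman estimate and a maximum principle. The
argument resembles the method by which Ilyin and Titi \cite{IT},
following \cite{GK}, \cite{Kuk}, found the small scales of the damped
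Navier--Stokes system. In that method the solution is estimated on a
complex contour that moves away from the real domain at constant speed. A
real drift does not contribute to $L_p$-norms on the contour, and a
viscosity-independent maximum principle leads to a length scale that the
Hilbert space technique misses. Our Carleman weight for the linearization about
the laminar flow can be read as a contour that recedes to infinity as $t\to-\infty$.
As in \cite{IT}, the real drift drops out.
The maximum principle then bounds the wall stress by $\rho^{1/2}$, which is
the decisive estimate (see Remark~\ref{R:L2}). We also let the contour
accelerate, and this takes the place of the spectral gap.

Several other ideas are borrowed. The instability of the Kolmogorov flow is
due to Meshalkin and Sinai \cite{MS}. Convex time weights go back to
Carleman estimates, see \cite{AN}. Solutions with a growing strip of
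analyticity were constructed for vortex sheets in \cite{DR}, and the
comparison of the decay of an error with the growth allowed by the energy
inequality is Grenier's \cite{Gr}. The production of low modes by the
stress of decaying oscillations was used in \cite{BP}, \cite{CP},
\cite{Pal}. In those works the oscillations are prescribed at the initial
time and live for a short time only.

In section~\ref{S:cell} we construct ancient solutions on a periodic cell.
The estimates on the moving contour are obtained in
section~\ref{S:contour}, and (\ref{main}) is proved in
section~\ref{S:density}. By scaling we assume throughout that $\nu=1$ and
$L'=2\pi$. We write $\|\cdot\|$ for the $L_2$-norm in space and set
$\nabla^\perp=(\partial_2,-\partial_1)$,
$\theta^\perp=(\theta_2,-\theta_1)$.

\section{Instability of the decaying Kolmogorov flow}\label{S:cell}

Let $\alpha=3/5$. In this section we consider the unforced equations in
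variables $\tau$, $X$ on the torus with periods $2\pi/\alpha$ and $2\pi$.
All fields are solenoidal with zero mean, $\langle\cdot\rangle$ denotes the
mean over the torus, and $\|w\|^2=\langle|w|^2\rangle$. We set
$$
\rho=e^{-\tau},\qquad U_0=\sin X_2\,e_1,\qquad
\cL w=-B(U_0,w)-B(w,U_0).
$$
The field $\cU=\rho U_0+W$ is a solution if and only if
\begin{equation}\label{cell}
\partial_\tau W+AW-\rho\cL W+B(W,W)=0.
\end{equation}
If $w=\nabla^\perp\psi$ and $\omega=-\Delta\psi$, then $\cL$ acts on the
vorticity by
\begin{equation}\label{Lvort}
\omega\mapsto-\sin X_2\,\partial_1(\omega-\psi).
\end{equation}
Since the transport term is skew-symmetric,
\begin{equation}\label{half}
|\Re(\cL w,w)|\le\|w_1\|\,\|w_2\|\le\tfrac12\|w\|^2.
\end{equation}
We need an eigenvalue of $\cL$ that exceeds one half of this bound.

\begin{lemma}\label{L:eig} {\rm(Cf.~\cite{MS}.)}
There are $\sigma>1/4$ and smooth fields $\chi_\pm=\chi_e\pm\chi_o$,
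proportional to $e^{i\alpha X_1}$, such that
$\cL\chi_\pm=\pm\sigma\chi_\pm$. Here $\chi_e\ne0$ and $\chi_o\ne0$ contain
only the even and only the odd harmonics in $X_2$, respectively.
\end{lemma}
\begin{proof}
We write $\omega-\psi=\sum_l\zeta_le^{i(\alpha X_1+lX_2)}$. By
(\ref{Lvort}) the equation $\cL w=\sigma w$ becomes
$$
\mu\beta_l\zeta_l=\zeta_{l+1}-\zeta_{l-1},\qquad
\mu=\frac{2\sigma}\alpha,\qquad
\beta_l=\frac{\alpha^2+l^2}{\alpha^2+l^2-1}\,.
$$
For $\mu>0$ the continued fractions $r_l=1/(\mu\beta_l+r_{l+1})$, $l\ge1$,
converge and are positive and continuous in $\mu$. As $l\to\infty$ they
tend to the positive root of $r(\mu+r)=1$, which is less than $1$. The
sequence $\zeta_0=1$, $\zeta_l=-r_l\zeta_{l-1}$,
$\zeta_{-l}=(-1)^l\zeta_l$ therefore decays exponentially. It satisfies the
equations with $l\ne0$. Since $\beta_0=-9/16$, it satisfies the remaining
one if $r_1=9\mu/32$.

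We have $\beta_1=34/9$ and $\beta_2=109/84$. For $\mu=5/6$ this gives
$r_2<1$ and
$$
r_1>\frac{27}{112}>\frac{15}{64}=\frac{9\mu}{32}\,.
$$
For large $\mu$ the opposite inequality holds. Hence there is a root
$\mu>5/6$, that is, $\sigma>1/4$. Replacing $\zeta_l$ by $(-1)^l\zeta_l$
changes the sign of $\mu$.
\end{proof}

We fix $\sigma_2\in(1/4,\sigma)$ and set $[v,w]=((A-1)v,w)$, $Q(w)=[w,w]$.
By (\ref{Lvort}) the operator $\cL$ is skew with respect to
$[\cdot,\cdot]$, and $[B(W,W),W]=0$ for real $W$ on the torus. Hence for
real solutions of (\ref{cell}) or of its linearization at $W=0$
\begin{equation}\label{Q}
\partial_\tau\bigl(e^{2\tau}Q(W)\bigr)=-2e^{2\tau}\|(A-1)W\|^2\le0.
\end{equation}
Let $q$ and $n$ be the parts of $W$ with wave vectors $(\pm\alpha,0)$ and
$(0,\pm1)$. All other wave vectors have length greater than $1$. We set
$$
z_\pm=[W,\chi_\mp],\qquad D=|z_+|^2-|z_-|^2,\qquad Z=|z_+|^2+|z_-|^2.
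$$

\begin{lemma}\label{L:cone}
Let $W$ be a real solution of $(\ref{cell})$ with $Q(W)\le0$. Then for
$\tau\le0$
\begin{gather}
\|W-n\|_{H^1}\le C\|q\|,\qquad\|q\|^2\le CZ,\label{cone1}\\
\partial_\tau\|q\|^2\le C(\rho+\|W\|)\|q\|^2,\qquad
\partial_\tau D\ge(2\sigma\rho-C-C\|W\|)Z.\label{cone2}
\end{gather}
For the linearized equation the same holds without the terms $\|W\|$.
\end{lemma}
\begin{proof}
The first inequality follows directly from $Q(W)\le0$. Let $W'$ be the part
of $W$ proportional to $e^{i\alpha X_1}$. Since $Q\ge0$ for the horizontal
wave numbers other than $\pm\alpha$, we have $Q(W')\le0$. On the fields
proportional to $e^{i\alpha X_1}$ the form $Q$ is nondegenerate and has
exactly one negative square. By skewness $Q(\chi_+)=0$, so that
$Q(\chi_e)=-Q(\chi_o)<0$. Therefore $Q$ is coercive on the
$[\cdot,\cdot]$-orthogonal complement of $\chi_e$, and
$\|W'\|\le C|[W',\chi_e]|\le CZ^{1/2}$. This proves (\ref{cone1}).

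A quadratic term with horizontal wave number $\pm\alpha$ has a factor with
nonzero horizontal wave number, and that factor is $O(\|q\|)$ by
(\ref{cone1}). Testing (\ref{cell}) with $q$ we obtain the first inequality
in (\ref{cone2}). Testing with the smooth fields $(A-1)\chi_\mp$ we find
$$
\partial_\tau z_\pm=\pm\sigma\rho z_\pm+O\bigl((1+\|W\|)\|q\|\bigr),
$$
which gives the second one.
\end{proof}

We write $g\in\cO_\kappa$ if all derivatives of $g$ are
$O(e^{-\kappa'\rho})$ as $\tau\to-\infty$ for every $\kappa'<\kappa$. In
the presence of a parameter $\delta$ this includes the derivatives in
$\delta$ and is to hold locally uniformly in $\delta$.

\begin{lemma}\label{L:family}
The linearized equation has a real solution $w^\circ\in\cO_\sigma$,
$w^\circ\not\equiv0$, with horizontal wave numbers $\pm\alpha$. Equation
$(\ref{cell})$ has a smooth family of real solutions
$$
W(\tau,X;\delta)=\delta w^\circ+h,\qquad h\in\cO_{2\sigma},\qquad
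\tau,\delta\in\mathbb R,
$$
with $W(\cdot\,;0)=0$. All derivatives of $W$ decay exponentially as
$\tau\to+\infty$, locally uniformly in $\delta$.
\end{lemma}
\begin{proof}
We choose $\tau_*<0$ so that $2\sigma\rho-C\ge\sigma\rho$ for
$\tau\le\tau_*$. Let $\tau_j\to-\infty$ and solve the linearized equation
with the value $\Re\chi_+$ at $\tau_j$. At this time $Q=0$, $z_-=0$ and
$z_+\ne0$. By (\ref{Q}) Lemma~\ref{L:cone} applies, so $D$ is positive and
increasing. We normalize the solution by $D(\tau_*)=1$. Then (\ref{cone2})
gives
$$
Z(\tau_j)+\sigma\int_{\tau_j}^\tau\rho Z\le D(\tau)\le
C\rho^Ce^{-2\sigma\rho},\qquad\tau_j\le\tau\le\tau_*.
$$
By (\ref{cone1}) and the first inequality in (\ref{cone2}), the square of
the $H^1$-norm of the solution obeys the same bound. Parabolic smoothing on
time intervals of length $1/\rho$ costs only powers of $\rho$. A
subsequence therefore converges to a solution $w^\circ\in\cO_\sigma$ with
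$D(\tau_*)=1$.

Next we consider the equation $\partial_\tau h+Ah-\rho\cL h=F$ for
$\tau\le\tau_0\le0$, where $\|F\|_{H^{k-1}}\le e^{-\kappa\rho}$, $k\ge0$
and $\kappa>1/2$. By (\ref{half}) and interpolation
$$
\aligned
&\partial_\tau\|h\|^2\le\rho\|h\|^2+C\|F\|_{H^{-1}}^2,\\
&\partial_\tau\|h\|_{H^k}^2+c\|h\|_{H^{k+1}}^2\le
C\rho^{k+1}\|h\|^2+C\|F\|_{H^{k-1}}^2.
\endaligned
$$
Integrating from $-\infty$ we see that there is exactly one solution with
$\|h\|=o(e^{-\rho/2})$, and that
\begin{equation}\label{forward}
\|h\|_{H^k}\le C\rho^Ce^{-\kappa\rho},\qquad C=C(k,\kappa).
\end{equation}

Let $\delta$ be complex, $|\delta|\le M$, and let $1/2<\kappa_0<2\sigma_2$.
We take $F=-B(\delta w^\circ+h,\delta w^\circ+h)$ and use
$\|B(v,w)\|_{H^1}\le C\|v\|_{H^2}\|w\|_{H^2}$. By (\ref{forward}) this
defines a contraction of the set
$\{\|h\|_{H^2}\le e^{-\kappa_0\rho},\ \tau\le\tau_0\}$ if $-\tau_0$ is
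sufficiently large, depending on $M$. The fixed point is holomorphic in
$\delta$, real for real $\delta$, and independent of $M$. Repeated use of
(\ref{forward}) shows that $h\in\cO_{2\sigma}$. For real $\delta$ we
continue $\cU$ to all $\tau$ as a 2D periodic solution. Its smooth
dependence on the data and its exponential decay are classical.
\end{proof}

Let $\Sigma(\delta)$ be the traceless part of the total Reynolds stress
$$
R(\delta)=\int_{-\infty}^\infty
\langle\cU\otimes\cU-\rho^2U_0\otimes U_0\rangle\,d\tau,
\qquad\cU=\rho U_0+W(\cdot\,;\delta).
$$
This is a smooth function of $\delta$ with $\Sigma(0)=0$. We conclude the
section by showing that the stress can be made large.

\begin{theorem}\label{T:stress}
The function $\Sigma(\delta)$, $\delta\in\mathbb R$, is unbounded.
\end{theorem}
\begin{proof}
Since $W\in\cO_\sigma$, it follows from (\ref{Q}) that
$0\le-Q(W)\le\|q\|^2$. The function $E=\|\cU\|^2-\|\rho U_0\|^2$ satisfies
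$\partial_\tau E+2E=-2Q(W)$ and vanishes at $\pm\infty$. Therefore, with
$J=\int_{\mathbb R}\|q\|^2d\tau$, we have $E\le2J$ and
$\mathop{\mathrm{tr}}R=\int E\,d\tau\le J$. The field $q$ is vertical, so
$R_{22}\ge J$ and
$$
\Sigma_{22}-\Sigma_{11}=2R_{22}-\mathop{\mathrm{tr}}R\ge J.
$$

Suppose that $J$ is bounded uniformly in $\delta$. All constants below are
then independent of $\delta$. Only the modes with nonzero horizontal wave
numbers contribute to the equation for $n$, so that
\begin{equation}\label{n}
\|\partial_\tau n+n\|\le C\|q\|^2,\qquad
\|n(\tau)\|\le C\int_{-\infty}^\tau\|q\|^2\le C.
\end{equation}
Hence $\|W\|^2=E-2\rho(U_0,n)\le C\rho$ for $\tau\le0$. By (\ref{cone2})
there is $\tau_*<0$, independent of $\delta$, such that
$\partial_\tau D\ge2\sigma_2\rho Z$ for $\tau\le\tau_*$. Since
$D(-\infty)=0$ and $D(\tau_*)\le C$, we obtain
$$
2\sigma_2\int_{-\infty}^\tau\rho Z\le D(\tau)\le Ce^{-2\sigma_2\rho}.
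$$
Now (\ref{cone1}), (\ref{cone2}) and (\ref{n}) give
$\|W\|_{H^1}\le Ce^{-\sigma_2\rho}$, and so
$\|B(W,W)\|_{H^{-1}}\le Ce^{-2\sigma_2\rho}$. By (\ref{forward}) with $k=0$
the function $h$ is bounded for $\tau\le\tau_*$ uniformly in $\delta$. The
same is then true of $\delta w^\circ=W-h$, which is impossible.
\end{proof}

\section{Estimates on a moving contour}\label{S:contour}

We now linearize about $\rho U_0$ in the wide channel $0<X_2<\ell=2\pi N$
with no-slip walls. Here $N$ is a large integer. We write $y=X_2$,
$U=\sin y$, $I=(0,\ell)$, and consider fields proportional to
$e^{i\xi X_1}$, where $|\xi-\alpha|\le K/N$ and $K$ is fixed. The constants
do not depend on $N$ or $\xi$, and $N$ is assumed sufficiently large
depending on $K$.

Let $H_\xi$ be the space of the fields
$w=(\psi',-i\xi\psi)e^{i\xi X_1}$, $\psi\in H^1_0(I)$, with the norm of
$L_2(I)$. Let $\cX\subset H_\xi$ consist of the fields whose vorticity
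$\omega=\xi^2\psi-\psi''$ belongs to $H^1(I)$. Its norm is equivalent to
the $H^2$-norm of $w$. We set
$$
\|v\|_*=\sup\{|(v,w)|:\ \|w\|_\cX\le1\}.
$$
The operator $\cL$ is bounded in $H_\xi$ and in $\cX$, and (\ref{Lvort}),
(\ref{half}) remain valid. From now on $A$ is the no-slip Stokes operator.
For $v\in D(A)$ and $w\in\cX$ integration by parts gives
\begin{equation}\label{Green}
(Av,w)=-(v,\Delta w)-v_1'\bar w_1\big|_{y=0}^{y=\ell}.
\end{equation}

The first lemma describes the inviscid spectrum near a vertical line.

\begin{lemma}\label{L:spec}
There is $\gamma_0\in(1/4,\sigma_2)$ such that for all $N$ and $\xi$ as
above one can find $\gamma$, $|\gamma-\gamma_0|\le1/N$, and finitely many
eigenpairs $\cL\chi_m=\lambda_m\chi_m$ with the following properties.

{\rm(a)} $\|\sum a_m\chi_m\|_\cX\le C|a|_{l_2}$ and
$\|\chi_m\|_\infty\le CN^{-1/2}$.

{\rm(b)} $|\Re\lambda_m-\gamma|\ge c/N$, and an interval of length $1/N$
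contains at most $C$ of the numbers $\Re\lambda_m$.

{\rm(c)} If $\Re\lambda=\gamma$, then every $F\in\cX$ can be written as
$$
F=(\lambda-\cL)w+\sum a_m\chi_m,\qquad
\|w\|_\cX+|a|_{l_2}\le C\|F\|_\cX.
$$
\end{lemma}
\begin{proof}
Let $\Re\lambda>0$ and let $\omega_F$ be the vorticity of $F$. The equation
$(\lambda-\cL)w=F$ means that
$\omega=(\omega_F+i\xi U\psi)/(\lambda+i\xi U)$, that is,
\begin{equation}\label{Hill}
-\psi''+\Bigl(\xi^2-\frac{i\xi U}{\lambda+i\xi U}\Bigr)\psi=
\frac{\omega_F}{\lambda+i\xi U}\,,\qquad\psi(0)=\psi(\ell)=0.
\end{equation}
If $G$ is the Green operator of (\ref{Hill}) in $L_2(I)$, then
$\|(\lambda-\cL)^{-1}\|_{\cX\to\cX}\le C(1+\|G\|)$ for $\Re\lambda\ge1/4$.
For large $|\lambda|$ the resolvent is bounded, so it suffices to consider
a bounded set of $\lambda$.

On the left of (\ref{Hill}) we have a Hill operator with period $2\pi$
(see \cite{MW}). Let $\mathsf D(\lambda)=2\cos2\pi\eta$ be its
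discriminant, and let $\mathsf M(\lambda)$ be the value at $2\pi$ of the
homogeneous solution with $\psi(0)=0$, $\psi'(0)=1$. Both are holomorphic
for $\Re\lambda>0$. First let $\xi=\alpha$. As $\lambda\to\infty$,
$\mathsf D\to2\cosh2\pi\alpha$ and $\mathsf M$ has a nonzero limit, while
$\mathsf D(\sigma)=2$ by Lemma~\ref{L:eig}. Hence $\mathsf M$,
$\mathsf D^2-4$ and $\mathsf D'$ have at most countably many zeros. Using
Sard's theorem we choose $\gamma_0\in(1/4,\sigma_2)$ so that the line
$\Re\lambda=\gamma_0$ avoids these zeros and is transversal to the curve
$\{-2<\mathsf D<2\}$. There are then finitely many crossing points. Near
each of them $\eta\mapsto\lambda$ is conformal, and
$\Re(d\lambda/d\eta)\ne0$ for real $\eta$. These properties persist,
uniformly, for $\xi$ close to $\alpha$.

Near the line there are Floquet solutions $f_\pm=e^{\pm i\eta y}p_\pm(y)$
with $f_\pm(0)=1$, because $\mathsf M\ne0$ and $\mathsf D\ne\pm2$. The
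functions $p_\pm$ are $2\pi$-periodic and uniformly smooth, and the
Wronskian $\mathsf W$ of $f_+,f_-$ is bounded away from zero. The kernel of
$G$ is symmetric, and for $y\le y'$ it equals
$$
G(y,y')=\frac{(f_+-f_-)(y)\,
(e^{-i\eta\ell}f_+-e^{i\eta\ell}f_-)(y')}{2i\mathsf W\sin\eta\ell}\,.
$$
The numerator is at most $Ce^{|\Im\eta|(\ell-|y-y'|)}$ in modulus. Schur's
test gives
\begin{equation}\label{Gbound}
\|G\|\le C+C/\dist\bigl(\eta,(2N)^{-1}\mathbb Z\bigr).
\end{equation}
Away from the crossing points $|\Im\eta|\ge c$, and (c) holds with $a=0$.

Around each crossing point we take a disc in the $\eta$-plane of small
radius, comparable to a fixed constant, with real diameter
$[\eta_-,\eta_+]$, where $\eta_\pm\notin(2N)^{-1}\mathbb Z$. In this disc
the resolvent has simple poles at $\lambda_m=\lambda(\eta_m)$,
$\eta_m=m/2N$. Let $\psi_m=N^{-1/2}(f_+-f_-)$ at $\eta=\eta_m$, and let
$\chi_m$ be the eigenfunction with stream function $\psi_m$. By the formula
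for $G$ the residue at $\lambda_m$ is $F\mapsto a_m(F)\chi_m$, where
$$
a_m(F)=c_m\int_I\frac{\psi_m\omega_F}{\lambda_m+i\xi U}\,dy,
\qquad|c_m|\le C.
$$
The functions $e^{i\eta_my}$ are orthogonal on $(0,2\ell)$. Expanding
uniformly smooth $2\pi$-periodic functions $p_m$ in Fourier series, we
therefore have
$$
\Bigl\|\sum a_me^{\pm i\eta_my}p_m\Bigr\|\le CN^{1/2}|a|_{l_2}.
$$
This gives (a) and, by duality, $|a(F)|_{l_2}\le C\|F\|_\cX$. The counting
bound in (b) follows from $\Re(d\lambda/d\eta)\ne0$, and it allows us to
choose $\gamma$.

Finally, the operator function
$$
R_0F=(\lambda-\cL)^{-1}F-\sum_m\frac{a_m(F)\chi_m}{\lambda-\lambda_m}\,,
$$
where the sum is over the poles in one disc, is holomorphic in that disc.
By (\ref{Gbound}) and (a) its norm on the boundary circle is at most
$C/|\Im\eta|$. On this circle
$|\Im\eta|=|\eta-\eta_-||\eta-\eta_+|/(\eta_+-\eta_-)$. The maximum
principle for $(\eta-\eta_-)(\eta-\eta_+)R_0$ shows that $R_0$ is bounded
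in the concentric disc of half the radius. There (c) holds with $w=R_0F$.
\end{proof}

We pass to the time $s=-\rho$, for which $ds=\rho\,d\tau$. The linearized
operator becomes $\partial_s-\cL+|s|^{-1}A$. Let $s<s_1<0$, where $|s_1|$
is a large constant independent of $N$. We define $\phi$ by
$$
\phi(s_1)=0,\qquad\phi'(-\infty)=\gamma,\qquad
\phi''=\begin{cases}|s|^{-5/4},&|s|\le N^{8/5},\\
0,&|s|>N^{8/5}.\end{cases}
$$
Then
\begin{equation}\label{phi}
\gamma\le\phi'\le\gamma+4|s_1|^{-1/4}.
\end{equation}
For a field proportional to $e^{i\xi X_1}$, multiplication by
$e^{\pm\phi}$ is analytic continuation to the contour
$\Im X_1=\mp\phi(s)/\xi$. The velocity $U_0$ remains real on this contour.
Conjugating the adjoint operator by $e^\phi$, we are led to estimate $v$ in
terms of
\begin{equation}\label{g}
g=-\partial_sv+\phi'v-\cL^*v+|s|^{-1}Av,\qquad
\cL^*v=P(i\xi Uv-U'v_1e_2).
\end{equation}
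In the next two lemmas $v\in C^1((-\infty,s_1);D(A))$ has compact support
in $s$, the norm of $L_2(ds)$ or $L_2(ds;H_\xi)$ is denoted by
$\tn{\cdot}$, and
$$
\varkappa(s)=|v_1'(s,0)|+|v_1'(s,\ell)|
$$
is the wall stress.

\begin{lemma}\label{L:wall}
If $|s_1|$ is sufficiently large, then
\begin{equation}\label{wall}
\tn{\,|s|^{-1/2}\varkappa}\le C\tn{v}+C\tn{\,|s|^{1/4}g}.
\end{equation}
\end{lemma}
\begin{proof}
The first component of (\ref{g}) reads
\begin{equation}\label{v1}
-\partial_sv_1+(\phi'+\xi^2|s|^{-1})v_1-i\xi Uv_1-|s|^{-1}v_1''=g_1-i\xi p,
\end{equation}
where $\nabla p=(1-P)(i\xi Uv-U'v_1e_2+|s|^{-1}\Delta v)$. On the walls
$\Delta v_2=-i\xi v_1'$, so that
$|(\Delta v,\nabla p)|\le C\varkappa\|p\|_{H^1}$. Therefore
\begin{equation}\label{p}
\|p\|_\infty\le C\|p\|_{H^1}\le C\|v\|+C|s|^{-1}\varkappa.
\end{equation}

We multiply (\ref{v1}) by $\bar v_1/|v_1|$ and take the real part. The
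drift term $i\xi Uv_1$ drops out, and Kato's inequality gives
$$
(-\partial_s+\tfrac14-|s|^{-1}\partial_y^2)|v_1|\le|g_1|+|\xi p|.
$$
We extend the right-hand side by zero to $y>\ell$. By the maximum principle
$|v_1|$ is dominated by the solution of the corresponding Dirichlet problem
on the half-line $y>0$. The Dirichlet heat kernel $\mathsf K_r(y,y')$ of
the half-line satisfies
$$
\|\mathsf K_r(y,\cdot)\|_{L_1}\le Cyr^{-1/2},\qquad
\|\mathsf K_r(y,\cdot)\|_{L_2}\le Cyr^{-3/4},
$$
and the diffusion time between $s'$ and $s<s'$ is $r\ge(s'-s)/|s|$. We
divide by $y$, let $y\to0$, and argue in the same way at $y=\ell$. This
gives
$$
\varkappa(s)\le C\int_s^{s_1}e^{-(s'-s)/4}
\biggl(\frac{|s|^{1/2}\|p(s')\|_\infty}{(s'-s)^{1/2}}+
\frac{|s|^{3/4}\|g(s')\|}{(s'-s)^{3/4}}\biggr)ds'.
$$
We now use $|s|\le|s'|(1+s'-s)$, Young's convolution inequality and
(\ref{p}). The term $\tn{\,|s|^{-1}\varkappa}$ is absorbed by the left-hand
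side of (\ref{wall}).
\end{proof}

\begin{lemma}\label{L:Carleman}
If $|s_1|$ is sufficiently large, then $\tn{v}\le C\tn{\,|s|^{5/8}g}$.
\end{lemma}
\begin{proof}
We take the scalar product of (\ref{g}) with $v$ and integrate in $s$. By
(\ref{half}) and $\phi'\ge1/4$ we obtain $\tn v\le4\tn{v_2}+4\tn g$. The
field $F=P(v_2e_2)$ has vorticity $i\xi v_2$, and $v_2'=-i\xi v_1$. Hence
$\|F\|_\cX\le C\|v\|$ and $\|v_2\|^2=(v,F)\le C\|v\|_*\|v\|$. It follows
that
\begin{equation}\label{step1}
\tn v\le C\tn{\,\|v\|_*}+C\tn g.
\end{equation}

Next we estimate $z_m=(v,\chi_m)$. By (\ref{Green}) and
Lemma~\ref{L:spec}(a)
\begin{equation}\label{zm}
-z_m'+(\phi'-\bar\lambda_m)z_m=g_m+\tilde g_m,
\end{equation}
where
$$
\sum|g_m|^2\le C\|g\|^2+C|s|^{-2}\|v\|^2,\qquad
|\tilde g_m|\le CN^{-1/2}|s|^{-1}\varkappa.
$$
We set
$$
b=b_m=\phi'-\Re\lambda_m,\qquad d=\max(|s|^{-5/8},N^{-1}),\qquad
\mu=\frac b{b^2+d^2}\,.
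$$
Multiplying (\ref{zm}) by $\mu\bar z_m$ and integrating, we find
$$
\int(\mu b+\tfrac12\mu')|z_m|^2ds=
\Re\int\mu(g_m+\tilde g_m)\bar z_m\,ds.
$$
For $|s|<N^{8/5}$ we have $b'=d^2$, and therefore
$$
\mu b+\frac{\mu'}2=\frac{b^4+\frac12b^2d^2+\frac12d^4-bdd'}{(b^2+d^2)^2}
\ge\frac14-\frac{|d'|}{d^2}\ge\frac14-|s_1|^{-3/8}.
$$
For $|s|>N^{8/5}$ both $b$ and $d$ are constant, and $|b|\ge cd$ by
Lemma~\ref{L:spec}(b). In both cases $\mu b+\mu'/2\ge c$. Hence
$$
\tn{z_m}\le C\tn{(b_m^2+d^2)^{-1/2}(g_m+\tilde g_m)}.
$$
By Lemma~\ref{L:spec}(b) and $d\ge1/N$ we have
$\sum_m(b_m^2+d^2)^{-1}\le CN/d$. Since $1/d\le|s|^{5/8}$, summation over
$m$ gives
\begin{equation}\label{step2}
\tn{\,|z|_{l_2}}\le C\tn{\,|s|^{5/8}g}+C|s_1|^{-3/8}\tn v+
C|s_1|^{-3/16}\tn{\,|s|^{-1/2}\varkappa}.
\end{equation}

Finally, let $g^0=-\partial_sv+\gamma v-\cL^*v$. By (\ref{Green}) and
(\ref{phi})
$$
\|g^0\|_*\le C\|g\|+C|s_1|^{-1/4}\|v\|+C|s|^{-1}\varkappa.
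$$
The Fourier transform in $s$ gives $\hat g^0=(\bar\lambda-\cL^*)\hat v$,
where $\lambda$ runs over the line $\Re\lambda=\gamma$. For $F$ decomposed
as in Lemma~\ref{L:spec}(c) we have
$(\hat v,F)=(\hat g^0,w)+\sum\bar a_m\hat z_m$, so that
$\|\hat v\|_*\le C\|\hat g^0\|_*+C|\hat z|_{l_2}$. Plancherel's theorem
together with (\ref{step1}), (\ref{step2}) and (\ref{wall}) now yields
$$
\tn v\le C\tn{\,|s|^{5/8}g}+C|s_1|^{-3/16}\tn v.
$$
The last term is absorbed when $|s_1|$ is large.
\end{proof}

\begin{remark}\label{R:L2}
{\rm The $L_2$ energy estimates and the trace inequality give (\ref{wall})
only with $|s|^{-3/4}$ in place of $|s|^{-1/2}$. The proof of
(\ref{step2}) would then require $\phi''\gg1/|s|$, which is incompatible
with a bound like (\ref{phi}). Thus the argument depends on the maximum
principle used in Lemma~\ref{L:wall}.}
\end{remark}

Returning to the time $\tau$, we obtain the main result of this section.

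\begin{theorem}\label{T:linear}
There are $\sigma_1\in(1/4,\sigma_2)$ and $\tau_1<0$ with the following
property. Suppose that for $\tau\le\tau_1$ we are given $F(\tau)\in H_\xi$
and operators $\cL_1(\tau)$ in $H_\xi$, continuous in $\tau$, with
$\|F\|\le e^{-\sigma_2\rho}$ and $\|\cL_1\|\le\rho^{1/8}$. Then the no-slip
problem
$$
\partial_\tau w+Aw-\rho\cL w+\cL_1w=F,\qquad\tau\le\tau_1,
$$
has a solution such that, with $C$ independent of $N$ and $\xi$,
\begin{equation}\label{linear}
\sup_{\tau\le\tau_1}e^{2\sigma_1\rho}\|w\|_{H^1}^2+
\int_{-\infty}^{\tau_1}e^{2\sigma_1\rho}\|w\|_{H^2}^2\,d\tau\le C.
\end{equation}
\end{theorem}
\begin{proof}
We fix $s_1=-e^{-\tau_1}$ so that the preceding lemmas hold and
$\gamma_0+5|s_1|^{-1/4}<\sigma_2$. Let
$\mathcal P=\partial_s-\cL+|s|^{-1}(A+\cL_1)$. We have
$|s|^{5/8}\||s|^{-1}\cL_1\|\le|s_1|^{-1/4}$. Hence, after increasing
$|s_1|$ if necessary, Lemma~\ref{L:Carleman} applied to $e^\phi v$ gives
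$$
\tn{e^\phi v}\le C\tn{\,|s|^{5/8}e^\phi\mathcal P^*v}
$$
for all test functions $v$. By (\ref{phi}), $\tn{e^{-\phi}F}\le C$. The
Hahn--Banach theorem therefore provides a weak solution of
$\mathcal Pw=F/|s|$ with $\tn{\,|s|^{-5/8}e^{-\phi}w}\le C$.

Let $1/4<\sigma_1<\gamma_0$. By (\ref{phi}) the function
$\tilde w=e^{\sigma_1\rho}w$ and the expression
$\partial_\tau\tilde w+A\tilde w$ are bounded in
$L_2((-\infty,\tau_1);H_\xi)$. Maximal regularity for the positive
self-adjoint operator $A$ now gives (\ref{linear}), provided that
$\|w\|_{H^2}\le C\|Aw\|$ uniformly in $\ell$. For the latter we note that,
as in (\ref{p}), $\|\Delta w\|\le\|Aw\|+C\|w'\|_\infty$, and that
$\|w'\|_\infty^2\le C\|w\|_{H^1}\|w\|_{H^2}$ and
$\|w\|_{H^1}\le C\|Aw\|$.
\end{proof}

\section{Density of global trajectories}\label{S:density}

Let $\cR$ be the closure of $\cG$ in $H$. We recall that for $t>0$ the map
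$S(t)$ takes weakly convergent sequences in $H$ to strongly convergent
ones, and that it is continuous from $H$ to $V$. Since
$S(t)\cG\subset\cG$, we have $S(t)\cR\subset\cR$. If $a_j\in\cR$ and
$a_j\rightharpoonup a$, then $S(t)a\in\cR$ for all $t>0$, and hence
$a\in\cR$. Thus $\cR$ is weakly sequentially closed.

For a function $F(\tau,x,X)$, periodic in $X$, we set
$$
\{F\}(t,x)=F(N^2t,\,x,\,N'x_1,\,Nx_2).
$$
Here $N\to\infty$ along a sequence, $N'=N+O(1)$, and the sequence is such
that these functions are $L$-periodic in $x_1$. As before,
$\langle F\rangle$ is the mean in $X$.

\begin{lemma}\label{L:average}
Let $\Psi(\tau,x,X)$, $\tau\ge\tau_1$, $x\in\overline\Omega$, be smooth and
periodic in $X$, and let all its derivatives be $O(e^{-c\tau})$. Suppose
that for each $x$ the field $\cU=\nabla_X^\perp\Psi$ solves the unforced
Navier--Stokes equations in the variables $\tau,X$, and that
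$u^a=\nabla^\perp\{\Psi\}$ vanishes on $\partial\Omega$. Let $u^N$ be
solutions of $(\ref{NS})$ with $\|u^N-u^a\|\le C$ at $t_1=\tau_1/N^2$.
Then $u^N(1/N)$ is bounded in $H$, and for $\vphi\in\mathcal V$
$$
(u^N(1/N)-u^N(t_1),\vphi)\to
\int_\Omega\int_{\tau_1}^\infty\langle\cU\otimes\cU\rangle:\nabla\vphi
\,d\tau dx.
$$
\end{lemma}
\begin{proof}
We have $u^a=N\{\cU\}+O(e^{-c\tau})$ and
$|\nabla u^a|\le CN^2e^{-c\tau}$, where $\tau=N^2t$. Let $\Pi$ be the
pressure of $\cU$. In the expression
$$
\partial_tu^a+u^a\cdot\nabla u^a-\Delta u^a+N^2\nabla\{\Pi\}
$$
the terms of order $N^3$ cancel, and the rest is $O(N^2e^{-c\tau})$. The
energy inequality for $r=u^N-u^a$ gives
$$
\partial_t\|r\|\le CN^2e^{-cN^2t}(\|r\|+1)+C,
$$
so that $\|r\|\le C$ for $t_1\le t\le1/N$. This proves the first assertion.
It also shows that $u^N\otimes u^N-N^2\{\cU\otimes\cU\}$ is
$O(Ne^{-c\tau}+1)$ in $L_1(\Omega)$. We substitute this in
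\begin{equation}\label{weak}
\partial_t(u,\vphi)=(u\otimes u,\nabla\vphi)+(u,\Delta\vphi)+(fe_1,\vphi)
\end{equation}
and integrate over $[t_1,1/N]$. Only the term $N^2\{\cU\otimes\cU\}$
survives in the limit. By the Riemann--Lebesgue lemma it may be replaced by
its mean in $X$.
\end{proof}

For $\beta\in\mathbb R$ the system (\ref{NS}) has the laminar solution
$$
\bar u(t)=\bigl(\bar U(x_2)+\beta e^{-t/4}\sin(x_2/2)\bigr)e_1,\qquad
-\bar U''=f,\quad\bar U(0)=\bar U(2\pi)=0.
$$
We say that $g\in H$ is \emph{admissible} if
$$
g-P\div\Sigma(\delta(x))\in\cR\qquad
\text{for all real }\delta\in C_0^\infty(\Omega).
$$

\begin{lemma}\label{L:first}
The field $\bar u(0)$ is admissible.
\end{lemma}
\begin{proof}
Since $\cR$ is closed, we may assume that $\delta$ is a trigonometric
polynomial in $x_1$ with coefficients in $C_0^\infty(0,2\pi)$. Let $N$ be
an integer and let $\alpha N'L\in2\pi\mathbb Z$. Let
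$\Psi_W(\tau,X;\delta)$ be the stream function with zero mean of the
solution $W$ from Lemma~\ref{L:family}. We set
$$
u^\flat=\bar u+Ne^{-N^2t}\sin(Nx_2)e_1,\qquad
W^a=\nabla^\perp\{\Psi_W(\,\cdot\,;\delta(x))\}.
$$
Then $u^\flat$ is an exact solution of (\ref{NS}), and $W^a$ vanishes near
the walls. The splitting $W=\delta w^\circ+h$ induces a splitting
$W^a=W^a_1+W^a_2$.

We first work for $\tau\le\tau_1$, with $\tau_1$ from
Theorem~\ref{T:linear}. We use the variables $\tau=N^2t$, $X=Nx$ and divide
the velocities by $N$. This does not change their $L_2$-norms. Now
$u^\flat=\rho U_0+\bar u_N$, where
$\|\bar u_N\|_{W^{1,\infty}}\le CN^{-1}\rho^{1/8}$. The linearization about
$u^\flat$ is
$$
\mathcal P_N=\partial_\tau+A-\rho\cL+\cL_1,\qquad
\cL_1w=B(\bar u_N,w)+B(w,\bar u_N).
$$
Let $E_1=\mathcal P_NW^a_1$ and $E_2=\mathcal P_NW^a_2+B(W^a,W^a)$. By the
equations for $w^\circ$ and $h$, the leading terms in these expressions are
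gradients. Each remaining term contains a derivative of $\delta(X/N)$, or
the factor $N'/N-1$, or $\bar u_N$, and so carries a factor $1/N$. The area
of the domain is $O(N^2)$. Therefore Lemma~\ref{L:family} gives
$$
\|E_1\|\le Ce^{-\sigma_2\rho},\qquad\|E_2\|\le Ce^{-2\sigma_2\rho},\qquad
\|W^a\|_{W^{1,\infty}}\le Ce^{-\sigma_2\rho}.
$$

The field $E_1$ contains a fixed finite number of horizontal wave numbers,
all within $O(1/N)$ of $\pm\alpha$. We apply Theorem~\ref{T:linear} to the
positive ones and use complex conjugation for the negative ones. This gives
a real solution of $\mathcal P_Nw=-E_1$ that satisfies (\ref{linear}), with
the norms now taken over the whole domain. As $w$ has the same wave
numbers, the one-dimensional Sobolev inequality gives
$\|w\|_\infty\le C\|w\|_{H^1}$ and $\|\nabla w\|_\infty\le C\|w\|_{H^2}$.
Hence $\tilde u=u^\flat+W^a+w$ satisfies the no-slip condition and solves
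the equation up to the error
$$
E=E_2+B(W^a,w)+B(w,W^a)+B(w,w),\qquad\|E\|\le Ce^{-2\sigma_1\rho}.
$$

Let $u_j$ be the exact solution that coincides with $\tilde u$ at the time
$\tau_j$, where $\tau_j\to-\infty$. By (\ref{half}) the difference
$r=u_j-\tilde u$ satisfies
$$
\partial_\tau\|r\|\le\bigl(\tfrac12\rho+\rho^{1/8}+k(\tau)\bigr)\|r\|+\|E\|,
$$
where $k=C\|\nabla(W^a+w)\|_\infty$ and $\int_{-\infty}^{\tau_1}k\le C$.
Since $2\sigma_1>1/2$, Gronwall's inequality gives
$\|r\|\le Ce^{-\rho/2}$, uniformly in $j$ and $N$. Letting $j\to\infty$
along a subsequence we obtain a solution $u^N$, defined for all times, with
\begin{equation}\label{past}
\|u^N-u^\flat-W^a\|\le Ce^{-\rho/4},\qquad\tau\le\tau_1.
\end{equation}
It grows at most exponentially as $t\to-\infty$. Therefore $u^N(t)\in\cG$
for every $t$.

We return to the original variables. By (\ref{past}), for $t\le t_1$ we
have $\|u^N-u^\flat\|\le CNe^{-\rho/4}$ and
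$$
\bigl\|u^N\otimes u^N-u^\flat\otimes u^\flat-
N^2\{\cU\otimes\cU-\rho^2U_0\otimes U_0\}\bigr\|_{L_1}
\le CN\rho e^{-\rho/4},
$$
where $\cU=\rho U_0+W(\cdot\,;\delta(x))$. We subtract (\ref{weak}) for
$u^\flat$ from (\ref{weak}) for $u^N$ and integrate over $(-\infty,t_1)$.
Since $(u^\flat(t_1),\vphi)\to(\bar u(0),\vphi)$, this gives
$$
(u^N(t_1)-\bar u(0),\vphi)\to\int_\Omega\int_{-\infty}^{\tau_1}
\langle\cU\otimes\cU-\rho^2U_0\otimes U_0\rangle:\nabla\vphi\,d\tau dx.
$$
For $t\ge t_1$ we apply Lemma~\ref{L:average} with
$\Psi=-\rho\cos X_2+\Psi_W$, which is possible by (\ref{past}). Constant
matrices and multiples of the identity are orthogonal to $\nabla\vphi$.
Hence $u^N(1/N)\rightharpoonup\bar u(0)-P\div\Sigma(\delta)$ in $H$, and
this limit belongs to $\cR$.
\end{proof}

So far the stress is confined to the curve $\Sigma(\delta)$. We remove this
restriction by letting $\delta$ oscillate. Using Theorem~\ref{T:stress} we
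choose numbers $\delta_k$ such that $\Lambda_k=|\Sigma(\delta_k)|\to\infty$
and $\Sigma(\delta_k)/\Lambda_k\to\Sigma_\infty$. The matrix
$\Sigma_\infty$ is symmetric, traceless and nonzero.

\begin{lemma}\label{L:second}
Let $g$ be admissible, let the unit vector $\theta$ not be an eigenvector
of $\Sigma_\infty$, and let $a\in C_0^\infty(\Omega)$, $a\ge0$. Then
$g-P\div(a\,\theta^\perp\otimes\theta^\perp)$ is admissible.
\end{lemma}
\begin{proof}
Let $\Theta(x,\vartheta)$ be real, smooth, $2\pi$-periodic in $\vartheta$
and zero near $\partial\Omega$. We take $N'=N\to\infty$ with
$N\theta_1L\in2\pi\mathbb Z$ and set $\vartheta=\theta\cdot X$. By
assumption
$$
u_0^N=g-P\div\Sigma(\Theta(x,N\theta\cdot x))\in\cR.
$$
We decompose
$$
\bigl(\Sigma(\Theta)-\langle\Sigma(\Theta)\rangle\bigr)\theta=
\mathsf a\,\theta+\mathsf b\,\theta^\perp.
$$
Then $\div\{\Sigma(\Theta)\}=\nabla\{\mathsf a\}+\nabla^\perp\{\mathsf b\}
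+O(1)$, so that $u_0^N+\nabla^\perp\{\mathsf b\}$ is bounded in $H$. The
stream function $\Psi=-e^{\tau\partial_\vartheta^2}\mathsf b$ defines a
parallel flow $\cU=\partial_\vartheta\Psi\,\theta^\perp$. This is an exact
solution in the variables $\tau,X$, and
$$
\int_0^\infty\langle\cU\otimes\cU\rangle\,d\tau=
\tfrac12\langle\mathsf b^2\rangle\,\theta^\perp\otimes\theta^\perp.
$$
Also, $(u_0^N,\vphi)\to(g-P\div\langle\Sigma(\Theta)\rangle,\vphi)$ for
$\vphi\in\mathcal V$. Lemma~\ref{L:average} with $\tau_1=0$, applied to
$S(t)u_0^N\in\cR$, shows that
\begin{equation}\label{stage2}
g-P\div\bigl(\langle\Sigma(\Theta)\rangle+
\tfrac12\langle\mathsf b^2\rangle\,\theta^\perp\otimes\theta^\perp\bigr)
\in\cR.
\end{equation}

Now let $\delta\in C_0^\infty(\Omega)$. We have
$b_\infty=\theta^\perp\cdot\Sigma_\infty\theta\ne0$. For large $k$ the
function $p=2a/(\Lambda_kb_\infty)^2$ takes values in $[0,1/2]$. With a
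$2\pi$-periodic mollifier $j_\varepsilon\ge0$ we set
$$
\Theta(x,\vartheta)=\delta(x)+(\delta_k-\delta(x))
\int_0^{2\pi p(x)}j_\varepsilon(\vartheta-\vartheta')\,d\vartheta'.
$$
For any smooth $F$, as $\varepsilon\to0$,
$$
\langle F(\Theta)\rangle\to(1-p)F(\delta)+pF(\delta_k).
$$
The convergence is weak in $H^1(\Omega)$, because
$\langle|\nabla_x\Theta|\rangle$ is bounded uniformly in $x$ and
$\varepsilon$. Since $\cR$ is weakly sequentially closed, (\ref{stage2})
remains true when the matrix in brackets is replaced by its limit
$$
\Sigma(\delta)+p\,\Xi_k+\tfrac12p(1-p)(\theta^\perp\cdot\Xi_k\theta)^2\,
\theta^\perp\otimes\theta^\perp,\qquad
\Xi_k=\Sigma(\delta_k)-\Sigma(\delta).
$$
As $k\to\infty$ this matrix converges in $C^1(\overline\Omega)$ to
$\Sigma(\delta)+a\,\theta^\perp\otimes\theta^\perp$, which proves the
lemma.
\end{proof}

We are now in a position to prove the main result.

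\begin{theorem}\label{T:main}
For all $\nu,L,L'>0$ and $f\in L_2(0,L')$ the set $\cG$ of the system
$(\ref{NS})$ is dense in $H$ and in $V$. In particular, $S(t)H$ is dense in
$H$ for every $t>0$.
\end{theorem}
\begin{proof}
Lemma~\ref{L:second} applies to $\theta^\perp$ as well as to $\theta$.
Since $\theta\otimes\theta+\theta^\perp\otimes\theta^\perp=\mathrm{Id}$ and
$P\nabla a=0$, the two choices produce opposite increments of $g$. Every
real $a\in C_0^\infty(\Omega)$ is a difference of nonnegative functions of
this class, so the lemma holds for $a$ of any sign. We use it for two
directions that are neither parallel nor orthogonal. The two matrices
$\theta^\perp\otimes\theta^\perp$ and $\mathrm{Id}$ span the symmetric
matrices. Starting from Lemma~\ref{L:first} and taking $\delta=0$ at the
end, we obtain
$$
\bar u(0)-P\div\Xi\in\cR\qquad
\text{for every symmetric }\Xi\in C_0^\infty(\Omega).
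$$

If $v\in H$ is orthogonal to all such $P\div\Xi$, then
$\nabla v+\nabla v^T=0$. Thus $v$ is a rigid motion that is periodic in
$x_1$ and tangent to the walls, that is, a multiple of $e_1$. Consequently
$\cR$ contains every $u\in H$ with
$\int_\Omega u_1=\int_\Omega\bar u_1(0)$. By varying $\beta$ we can give
this integral any value. Hence $\cR=H$.

Finally, let $u\in V$, and let $u_j\in\cG$, $u_j\to u$ in $H$. For $t>0$ we
have $S(t)u_j\in\cG$ and $S(t)u_j\to S(t)u$ in $V$, while $S(t)u\to u$ in
$V$ as $t\to0^+$. Therefore $\cG$ is dense in $V$.
\end{proof}

\section{Concluding remarks}\label{S:Conclusion}

The Bardos--Tartar conjecture holds, in its strong form, for the 2D channel
with no-slip walls. The identity (\ref{enstrophy}) enters the proof only on
the auxiliary periodic cell. At the walls it is replaced by the
viscosity-independent bound (\ref{wall}), in whose proof the real drift drops out
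as in \cite{IT}, \cite{Kuk}.

The geometry and the form of the force are used to produce exact laminar
solutions of arbitrarily high frequency. We do not treat forces that depend
on $x_1$, or general bounded domains, where no such solutions are at hand.
In these cases the no-slip problem remains open.

\end{document}
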